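\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\crit}{crit}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\RO}{RO}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\res}{\mathord{\upharpoonright}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[The tree property everywhere]{The tree property at every regular cardinal above $\aleph_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Starting from two extendible cardinals, we construct a transitive model of ZFC in which every regular cardinal greater than $\aleph_1$ has the tree property. This answers a question of Foreman and Magidor.
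\end{abstract}

\maketitle

\section{Introduction}

A regular cardinal $\lambda$ has the tree property, written $TP(\lambda)$, if every tree of height $\lambda$ with levels of size less than $\lambda$ has a cofinal branch. The property fails at $\aleph_1$. Mitchell \cite{Mi} forced it at $\aleph_2$, and Magidor and Shelah \cite{MS} at $\aleph_{\omega+1}$. Longer and longer intervals were treated by Abraham \cite{Ab}, Cummings and Foreman \cite{CF}, Neeman \cite{N2} and Unger \cite{U2}. Cummings, Hayut, Magidor, Neeman, Sinapova and Unger \cite{C+} reached all regular cardinals in $[\aleph_2,\aleph_{\omega^2+3}]$, with $\aleph_{\omega^2}$ strong limit. For many successors of singular cardinals at once, see \cite{GH} and \cite{Ad}.

The aim behind these results is a question raised by Foreman and by Magidor: can all regular cardinals above $\aleph_1$ have the tree property simultaneously? The hardest cardinals are the first two successors of a singular strong limit $\mu$, since $TP(\mu^{++})$ implies $2^\mu>\mu^+$ \cite{Sp}. For one such $\mu$, $TP(\mu^{++})$ was obtained in \cite{CF} for countable cofinality, and by Golshani and Mohammadpour \cite{GM} for any given cofinality. The corresponding results for $TP(\mu^+)$ with $2^\mu>\mu^+$ are due to Neeman \cite{N1} and Sinapova \cite{Si}. Globally, only consequences of the desired statement were known to be consistent. For instance, weak square and SCH can fail together on a club \cite{BLU}, and weak square can fail at all singular cardinals \cite{JP}. We answer the question positively.

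\begin{theorem}[Main theorem]\label{main}
Suppose that $\kappa$ is extendible and that there are at least $\kappa$ supercompact cardinals above it. Then some generic extension contains a transitive model of ZFC of height $\kappa$ which satisfies:
\begin{enumerate}
\item $TP(\lambda)$ for every regular $\lambda>\aleph_1$.
\item $2^\mu>\mu^+$ for every infinite cardinal $\mu$.
\item $\square^*_\mu$ fails for every uncountable cardinal $\mu$.
\end{enumerate}
\end{theorem}

The hypothesis holds if there is a second extendible cardinal above $\kappa$. Items (2) and (3) follow from (1) by theorems of Specker and Jensen.

The natural approach would be Radin forcing, but its diagonal version creates weak squares at some points of the generic club \cite{BLU}. We do not try to keep a large cardinal regular. Instead we consider \emph{stages}: set generic extensions in which the tree property holds on an initial segment of the regular cardinals above $\aleph_1$. We show that any set-length list of tasks, each achievable by passing to a further stage, can be achieved in one stage. The forcings for the tasks are inserted between the points of a diagonal supercompact Magidor sequence. A generic union of stages then satisfies Replacement.

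Section 2 contains the branch lemmas. In Section 3 we apply them to iterations of Mitchell forcing. Section 4 prepares the ground model and introduces stages. The main forcing, which takes limits of stages, is built in Section 5, and Section 6 assembles the final model.

\section{Boolean Trees and Branch Lemmas}

A poset is $\chi$-closed if its decreasing sequences of length less than $\chi$ have lower bounds. Products have full support unless stated otherwise. We write $N[\bb P]$ for a $\bb P$-generic extension of $N$. When models are compared, ``sequence'' means sequence of ordinals. For background see \cite{Cu}. We use two facts about a regular uncountable $\chi$.
\begin{itemize}
\item (Easton) Let $\bb P$ be $\chi$-c.c.\ and $\bb X$ be $\chi$-closed in $N$. Then $\bb P$ is $\chi$-c.c.\ in $N[\bb X]$, and $\bb X$ adds no ${<}\chi$-sequences over $N[\bb P]$. Every dense open subset of $\bb X$ in $N[\bb P]$ contains a dense set from $N$.
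\item (Unger \cite{U1}) If $\bb K\times\bb K$ is $\chi$-c.c., then $\bb K$ adds no new subset of $\chi$ whose proper initial segments all lie in the ground model.
\end{itemize}
In this section we work in a model $W$ in which $\lambda$ is regular and uncountable.

\begin{definition}[Boolean tree]
Let $R$ be a Boolean algebra and $w<\lambda$ an infinite cardinal. Put $T=\lambda\times w$, with levels $T_\gamma=\{\gamma\}\times w$. An \emph{$R$-tree} of height $\lambda$ and width $w$ assigns a value $[t<t']\in R$ whenever $t$ is on a lower level than $t'$, so that:
\begin{enumerate}
\item $[t<t']\wedge[t'<t'']\le[t<t'']$.
\item If $t'$ is above level $\gamma$, then the values $[t<t']$ for $t\in T_\gamma$ are pairwise disjoint and have join $1$.
\end{enumerate}
A \emph{thread} is a family $\langle(c_\gamma,t_\gamma):\gamma\in J\rangle$, where $J\subseteq\lambda$ is unbounded, $0\ne c_\gamma\in R$, $t_\gamma\in T_\gamma$, and $c_\gamma\wedge c_{\gamma'}\le[t_\gamma<t_{\gamma'}]$ for $\gamma<\gamma'$ in $J$.
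\end{definition}

A generic filter on $R$ turns $T$ into a tree. We write $[t\perp t']$ for the value of ``$t$ and $t'$ are incomparable''. If $R$ is $\lambda$-c.c.\ and there is a thread, then some condition forces unboundedly many $c_\gamma$ into the generic filter, and so forces a cofinal branch. The levels of a tree can always be padded with terminal nodes. Hence we have the following criterion, which we use without further mention: \emph{a complete $\lambda$-c.c.\ algebra $R$ which forces $\lambda=|w|^+$ forces $TP(\lambda)$, provided that for all $c\neq0$ every $R\res c$-tree of height $\lambda$ and width $w$ has a thread.}

\begin{definition}
A \emph{centering} is a family $\langle F_s:s\in S\rangle$ of proper filters with union $R\setminus\{0\}$, whose \emph{size} $|S|$ is less than $\lambda$. Write $t<_st'$ if $[t<t']\in F_s$. An \emph{$s$-branch of} $Y\subseteq T$ is a $<_s$-chain in $Y$ which is closed under $<_s$-predecessors in $Y$. If $Y$ is not mentioned, it is $T$.
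\end{definition}

The relation $<_s$ is transitive, and the predecessors of a node form a chain. So two distinct cofinal $s$-branches have bounded intersection. Fix a Boolean tree $T$ with a centering.

\begin{lemma}[Gluing lemma]\label{glue}
For $s\in S$ let $\mathcal B_s$ be a set of fewer than $\lambda$ cofinal $s$-branches. Suppose that for nodes $t$ on unboundedly many levels there is $c\ne0$ such that $t\in\bigcup\mathcal B_s$ whenever $c\in F_s$. Then $T$ has a thread.
\end{lemma}

\begin{proof}
Choose $\gamma_0$ above the intersection of any two distinct members of any $\mathcal B_s$. Shrinking the $c$'s and thinning out, we get one node $t_0\in T_{\gamma_0}$ and pairs $(c,t)$ as in the hypothesis, on unboundedly many distinct levels, with $c\le[t_0<t]$. Take two of them, with $t$ lower than $t'$. If $c\wedge c'\wedge-[t<t']$ is nonzero, it lies in some $F_s$. Then $t$ and $t'$ lie on members of $\mathcal B_s$ which contain $t_0$, and hence on the same member. So $[t<t']\in F_s$, a contradiction.
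\end{proof}

\begin{definition}
Let $\nu\le w<\lambda$ be infinite. An elementary embedding $j$ with domain $W$, defined in a generic extension $W[\bb P]$, is \emph{$(\lambda,\nu,w)$-tame} if $\crit(j)>w$, $\sup j[\lambda]<j(\lambda)$, and:
\begin{enumerate}
\item Every set of at most $\nu$ ordinals in $W[\bb P]$ is covered by a set in $W$ of $W$-size less than $\lambda$.
\item Let $Y\in W$ be a subset of a centered Boolean tree of height $\lambda$ in $W$, with at most $w$ nodes on each level. Let $D\in W$ be unbounded in $\lambda$. If $\langle b_i:i<\nu\rangle\in W[\bb P]$ is a family of branches of $Y$ whose union meets every level in $D$, then some $b_i$ is cofinal and belongs to $W$.
\end{enumerate}
\end{definition}

The next lemma is a variant of a branch lemma of Unger \cite[Section 2.4]{C+}.

\begin{lemma}\label{tame}
Clauses (1) and (2) hold for $\bb P=\bb K\times\bb X$ under the following assumptions.
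\begin{enumerate}
\item[(a)] $\bb K\times\bb K$ is $\lambda$-c.c.\ in $W$.
\item[(b)] $\bb X\times\bb X$ adds no $\nu$-sequences over $W[\bb K]$.
\item[(c)] $W[\bb K]$ is a $\chi$-c.c.\ extension of a model $N'$ in which $\bb X$ is $\chi$-closed.
\item[(d)] For some $\rho<\chi$, we have $(2^{<\rho})^{N'}<\lambda$, and $(2^\rho)^{N'}$ has size greater than $w$ in $W[\bb K]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Clause (1) is clear. By (a), every cofinal branch in $W[\bb K]$ is in $W$. So work in $W[\bb K]$, and suppose that $q\in\bb X$ forces that the $\dot b_i$ meet every level in $D$ and that none of them is a cofinal branch from $W[\bb K]$. By (b), we may assume that $q$ decides the relation $<_{s_i}$ of each $\dot b_i$, which $\dot b_i$ are cofinal, and a bound for the others. We discard the bounded ones together with an initial segment of $D$.

Fix $i$, and call a node \emph{possible} for $q'$ if an extension of $q'$ forces it into $\dot b_i$. For $q',q''\le q$, some node possible for $q'$ is $<_{s_i}$-incomparable with a node possible for $q''$. Otherwise any two nodes possible for $q'$ would have a common upper bound, so these nodes would form a chain, and $q'$ would force $\dot b_i$ to be that chain.

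By (b), the pairs $(q',q'')$ which force incomparable nodes into $\dot b_i$ for every $i$ form a dense open set below $(q,q)$. By (c), it has a dense subset in $N'$. So we can build in $N'$ a decreasing tree $\langle q_x:x\in 2^{\le\rho}\rangle$ below $q$, in which each pair $(q_{x^\frown0},q_{x^\frown1})$ lies in this set. In $W[\bb K]$, choose $\gamma\in D$ above all the witnessing nodes. For each $x\in(2^\rho)^{N'}$, extend $q_x$ to force a specific node of level $\gamma$ into a specific $\dot b_i$. By (d), two different $x$'s give the same node and the same $i$. This node has two incomparable predecessors, which is impossible.
\end{proof}

The following is an abstract form of Neeman's passage from stems to branches \cite{N1}.

\begin{lemma}\label{thread}
Suppose that $T$ has a cofinal $s$-branch, that $S=\bigcup_{k<\tau}S_k$ with $1\le\tau<\lambda$, and that any $\tau$ members of $F_s$ have a lower bound in $F_s$. Suppose that for each $k$ there is a $(\lambda,\nu,w)$-tame embedding for some $w\ge\nu\ge|S_k|$. Then $T$ has a thread.
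\end{lemma}

\begin{proof}
Let $Y$ be the branch. Fix $k$, a suitable $j$, and $u\in j(Y)$ on a level at least $\sup j[\lambda]$. For $r\in S_k$, the set $b_r=\{t\in Y:j(t)<_{j(r)}u\}$ is an $r$-branch of $Y$. By covering, $W$ contains a sequence $\langle\mathcal B^k_r:r\in S_k\rangle$, where $\mathcal B^k_r$ consists of fewer than $\lambda$ cofinal $r$-branches of $Y$, and contains $b_r$ if $b_r$ is cofinal and in $W$.

Call $t\in Y$ \emph{$k$-good} if there is $c\in F_s$ such that $t\in\bigcup\mathcal B^k_r$ for all $r\in S_k$ with $c\in F_r$. If $t$ is not $k$-good, apply $j$ to this fact and take $c=[j(t)<u]\in j(F_s)$. As $j(S_k)=j[S_k]$, we get $r\in S_k$ with $t\in b_r\setminus\bigcup\mathcal B^k_r$. Thus the branches $b_r\notin\mathcal B^k_r$ cover the nodes which are not $k$-good. By tameness these nodes form a bounded set.

So every sufficiently high $t\in Y$ is $k$-good for all $k$, and one $c\in F_s$ witnesses this for all $k$. Apply Lemma \ref{glue} to the downward closures of the members of the $\mathcal B^k_r$.
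\end{proof}

\begin{corollary}\label{wide}
If $T$ has width $w$, $|S|\le\nu$, and there is a $(\lambda,\nu,w)$-tame embedding $j$, then $T$ has a thread.
\end{corollary}

\begin{proof}
Take $u$ on level $\sup j[\lambda]$ of $j(T)$. Since $j(T_\gamma)=j[T_\gamma]$ and $j(S)=j[S]$, the branches $\{t:j(t)<_{j(s)}u\}$ for $s\in S$ meet every level. So one of them is cofinal and in $W$. Apply Lemma \ref{thread} with $\tau=1$.
\end{proof}

For the rest of the section, $\lambda=\mu^+$, where $\mu$ is singular of cofinality $\tau$ and $\mu^{<\tau}=\mu$. The tree $T$ has width $\mu$.

\begin{definition}
A centering is a \emph{$\mu$-centering} if $S=\bigcup_{k<\tau}S_k$ with $|S_k|<\mu$, and:
\begin{enumerate}
\item For each $s$, any $\tau$ members of $F_s$ have a lower bound in $F_s$.
\item If $s\in S_k$ and $c\notin F_s$, then $F_s\cup\{-c\}\subseteq F_r$ for some $r\in S_k$.
\end{enumerate}
Following \cite{MS}, a \emph{narrow subsystem} consists of an unbounded $I\subseteq\lambda$ and sets $S'\subseteq S$ and $Y_\gamma\subseteq T_\gamma$ ($\gamma\in I$), all of size at most some fixed $\nu<\mu$, with this property: for $\gamma<\gamma'$ in $I$ there are $t\in Y_\gamma$, $t'\in Y_{\gamma'}$ and $s\in S'$ with $t<_st'$.
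\end{definition}

Assume from now on that our centering is a $\mu$-centering.

\begin{corollary}\label{narrowthread}
If $T$ has a narrow subsystem, and there are $(\lambda,\nu,\nu)$-tame embeddings for arbitrarily large $\nu<\mu$, then $T$ has a thread.
\end{corollary}

\begin{proof}
Let $j$ be tame for a $\nu$ which bounds the subsystem, and put $Y=\bigcup_{\gamma\in I}Y_\gamma$. Fix $\gamma^*\in j(I)\setminus\sup j[\lambda]$. Consider the branches $\{t\in Y:j(t)<_{j(s)}u\}$, for $s\in S'$ and $u\in j(Y)$ on level $\gamma^*$. There are at most $\nu$ of them, and they meet every level in $I$. So one is cofinal and in $W$, and Lemma \ref{thread} applies to its downward closure.
\end{proof}

The next proof uses a splitting tree as in \cite[Theorem 2.1]{MS}. Compare the theorem of \cite{TT} on special trees under Rado's conjecture.

\begin{lemma}[Narrowing lemma]\label{narrow}
Suppose that $|S|+\tau\le\nu<\mu$ and that a $\tau^+$-closed forcing adds a $(\lambda,\nu,\nu)$-tame embedding $j$. Then $T$ has a narrow subsystem.
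\end{lemma}

\begin{proof}
We use only clause (1) of the definition of a $\mu$-centering, so we may replace $R$ by its completion. Fix cardinals $\langle m_k:k<\tau\rangle$ cofinal in $\mu$. Let $u$ be the first node on level $\sup j[\lambda]$ of $j(T)$. For $Y\subseteq T_\gamma$ in $W$ put $d(Y)=\bigvee_{t\in j(Y)}[t<u]$. Then $d$ is a homomorphism on the subsets of each level, and
\begin{equation}\label{cover}
\bigvee_{k<\tau}d(\{\gamma\}\times m_k)=1.
\end{equation}
For $Y\subseteq T_{\gamma'}$ and $\gamma<\gamma'$, let $Y{\downarrow}\gamma$ be the set of $t\in T_\gamma$ with $[t<t']\ne0$ for some $t'\in Y$. It has size at most $|Y|\cdot\nu$, and $d(Y)\le d(Y{\downarrow}\gamma)$.

In the extension $\cf(\lambda)>\nu$. So there are $s\in S$, $k_0<\tau$ and a condition $q_0$ forcing that, for unboundedly many $\gamma<\lambda$, some $t\in j(\{\gamma\}\times m_{k_0})$ has $[t<u]\in j(F_s)$. Call these levels \emph{sharp}. Call $Y$ \emph{large} if $d(Y)\in j(F_s)$, and put $m=m_{k_0}+\nu$. Projecting down from sharp levels, we see that $q_0$ forces every level to have a large subset of size at most $m$.

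Call $q\le q_0$ \emph{wide} if some level has $\mu$ pairwise disjoint subsets of size at most $m$, each forced to be large by an extension of $q$. Suppose that all $q\le q_0$ are wide. Build a decreasing tree $\langle q_x:x\in\mu^{<\tau}\rangle$ below $q_0$, with levels $\gamma_x$ and pairwise disjoint sets $Y_{x^\frown\xi}\subseteq T_{\gamma_x}$ ($\xi<\mu$), such that $q_{x^\frown\xi}$ forces $Y_{x^\frown\xi}$ to be large. Take $\gamma$ above all $\gamma_x$. Choose $f:\tau\to\mu$ recursively so that
\[
Y_{f\res(k+1)}\cap\big((\{\gamma\}\times m_k){\downarrow}\gamma_{f\res k}\big)=\emptyset .
\]
A lower bound of the $q_{f\res k}$ forces $-d(\{\gamma\}\times m_k)\in j(F_s)$ for all $k$. This contradicts \eqref{cover} and the completeness of $j(F_s)$.

So fix $q\le q_0$ which is not wide. On each level take a maximal disjoint family of sets as in the definition of wideness, and let $Y_\gamma$ be its union. Then $|Y_\gamma|<\mu$. Moreover, $q$ forces that $d(Y_\gamma)$ meets every member of $j(F_s)$. For otherwise, removing $Y_\gamma$ from a large set of size at most $m$ would leave a large set, against maximality. In particular, $Y_\gamma$ is large when $\gamma$ is sharp.

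Hence the set $I$ of $\gamma$ such that some extension of $q$ forces $Y_\gamma$ to be large is unbounded. Thin it out so that the $|Y_\gamma|$ are bounded below $\mu$. For $\gamma<\gamma'$ in $I$, some extension of $q$ forces $d(Y_\gamma)\wedge d(Y_{\gamma'})\ne0$. By elementarity, $[t<t']\ne0$ for some $t\in Y_\gamma$ and $t'\in Y_{\gamma'}$. We take $S'=S$.
\end{proof}

The splitting argument in our last lemma goes back to Sinapova and Unger \cite{SU}; see also \cite[Section 2.5]{C+}.

\begin{lemma}[Transfer lemma]\label{transfer}
Let $W'$ be an extension of $W$ with no new $\tau$-sequences, in which $\lambda$ is regular. Suppose that for each $\nu<\mu$ we can write $W'=W[\bb X\times\bb X']$, where $\bb X$ is $\tau^+$-closed, $|\bb X'|<\mu$, and all $\nu$-sequences of $W'$ lie in $W[\bb X']$. If $T$ has a thread in $W'$, then it has one in $W$.
\end{lemma}

\begin{proof}
We first show that for $s\in S_k$, every cofinal $s$-branch in $W'$ is in $W$. Factor $W'$ for an infinite $\nu\ge|S_k|$. By mutual genericity, $\bb X$ adds no $\nu$-sequences to $W$. The small forcing $\bb X'$ adds no cofinal branch to $W[\bb X]$. So suppose that $q_0\in\bb X$ forces $\dot b$ to be a new cofinal $s$-branch. Define possible nodes as in Lemma \ref{tame}.

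For $r\in S_k$ with $F_r\supseteq F_s$, say that $q$ \emph{splits at $r$} if $[t\perp t']\in F_r$ for some $t,t'$ possible for $q$. Each $q\le q_0$ has $<_s$-incomparable possible nodes, so it splits at some $r$. By distributivity, there are $q_1\le q_0$ and a single $r$ such that every $q\le q_1$ splits at $r$.

\begin{claim}
For each $q\le q_1$ there are $q_\xi\le q$, nodes $v_\xi$ and $c_\xi\in F_r$, for $\xi<\mu$, such that $q_\xi\Vdash v_\xi\in\dot b$, and $c_\xi\wedge c_{\xi'}\le[v_\xi\perp v_{\xi'}]$ for $\xi\ne\xi'$.
\end{claim}

\begin{proof}
Take a generic filter containing $q$, and let $b$ be the branch. For each $t\in b$ there are a higher $t'\in b$ and a node $v$ possible for $q$ with $t<_sv$ and $[v\perp t']\in F_r$. This follows by density: split below a condition forcing $t\in\dot b$, and replace both nodes by higher possible ones.

Let $t_0$ be the least node of $b$. Let $t_{\xi+1}$ be the least $t'$ as above for $t=t_\xi$, and at limits take the least node of $b$ above the earlier ones. Since $\lambda$ stays regular, this defines $t_\xi$ for $\xi\le\mu$. The sequence can be computed in $W$ from $t_\mu$. So we can choose in $W$ witnesses $v_\xi$, and conditions $q_\xi\le q$ forcing them into $\dot b$. Put
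\[
c_\xi=[t_\xi<v_\xi]\wedge[t_\xi<t_\mu]\wedge[t_{\xi+1}<t_\mu]\wedge[v_\xi\perp t_{\xi+1}].
\]
For $\xi<\xi'$, the meet $c_\xi\wedge c_{\xi'}$ forces $v_\xi\perp t_{\xi+1}\le t_{\xi'}<v_{\xi'}$.
\end{proof}

Iterate the claim along $\mu^{<\tau}$, taking lower bounds at limits. This gives conditions $q_x$, and $v_x,c_x$ for $x$ of successor length. Let $\gamma$ be above all $v_x$. For $f\in\mu^\tau$, take a lower bound of the $q_{f\res i}$ which forces a node $z_f$ above level $\gamma$ into $\dot b$. Choose $c_f\in F_r$ below $c_{f\res(i+1)}\wedge[v_{f\res(i+1)}<z_f]$ for all $i<\tau$, and then $y_f\in T_\gamma$ with $c'_f=c_f\wedge[y_f<z_f]\ne0$. As $\mu^\tau>\mu\ge|S|$, there are $f\ne g$ with $y_f=y_g$ and $c'_f\wedge c'_g\ne0$. This meet forces $y_f$ to have two incomparable predecessors, a contradiction.

Now let $\langle(c_\gamma,t_\gamma):\gamma\in J\rangle\in W'$ be a thread. Let $b_s$ be the $<_s$-downward closure of the chain $\{t_\gamma:c_\gamma\in F_s\}$. The bounded $b_s$ have a common bound, and the cofinal ones are in $W$. For each $k$, the set of pairs $(s,b_s)$ with $s\in S_k$ and $b_s$ cofinal lies in a small extension of $W$. So it is covered by a set in $W$ of size less than $\mu$, and the $\tau$-sequence of these covers is in $W$. Thus the hypothesis of Lemma \ref{glue} holds in $W$.
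\end{proof}

\section{Iterations of Mitchell Forcing}

Work in a model $N$. A \emph{port} is an increasing sequence $p=\langle p_n:n<\omega\rangle$ such that each $p_n$ is supercompact and remains so after any $p_n$-directed closed forcing. A \emph{Cohen poset at $\rho$} is a poset $\Add(\rho,\zeta)$ with $\rho$ regular. The \emph{term poset} of a $\bb P$-name $\dot{\bb Q}$ consists of the names for conditions, ordered as forced by $1_{\bb P}$.

For $\xi<p_n$, let $f_n(\xi)$ be the least cardinal $\zeta\in[\xi,p_n)$ such that $\xi$ is not $\zeta$-supercompact, or $\xi$ if there is none. This is Menas's function, and it depends only on $V_{p_n}$. For every $\Lambda\ge p_n$ there is a $\Lambda$-supercompactness embedding $j$ with $j(f_n)(p_n)\ge\Lambda$. Indeed, take a $2^{\Lambda^{<p_n}}$-supercompactness ultrapower with $j(p_n)$ least.

\begin{definition}[Unit]
Let $p$ be a port and $\rho<\mu<p_0$, with $\rho$ regular and $\mu$ singular. Put $p_{-2}=\rho$, $p_{-1}=\mu^+$ and $\bb C_n=\Add(p_{n-2},p_n)$. We allow $\bb C_0$ to be computed in an inner model, but we require it to be $\omega_1$-closed, and $\chi$-Knaster for arbitrarily large regular $\chi<\mu$.

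Let $\bb U_0$ be trivial. Given $\bb U_n$, let $\bb T_n$ be the product over $\xi\in[p_{n-1},p_n)$, with supports of size less than $p_{n-1}$, of the term posets of $\bb U_n\times\bb C_n\res\xi$-names for conditions in $\Col(p_{n-1},f_n(\xi))$. Let $\bb U_{n+1}$ be the set $\bb U_n\times\bb C_n\times\bb T_n$, where $(u',a',t')\le(u,a,t)$ if $u'\le u$, $a'\le a$, and $(u',a'\res\xi)\Vdash t'(\xi)\le t(\xi)$ for all $\xi$.

The inverse limit $\bb U$ is a \emph{unit from $\mu$ to $p$ with base $\rho$}. It is \emph{ordinary} if $\bb C_0$ is computed in $N$. Its \emph{cover} is $\hat{\bb U}=\prod_n(\bb C_n\times\bb T_n)$.
\end{definition}

This is a version of the iteration of \cite{CF}. The use of a base below $\mu$ to cross a singular cardinal is as in \cite{U2}. We record the standard properties.

\begin{lemma}\label{unit}\
\begin{enumerate}
\item $\bb T_n$ is $p_{n-1}$-directed closed. Both $\bb T_n$ and $\bb U_{n+1}$ are $p_n$-Knaster of size $p_n$. The unit collapses all cardinals strictly between $p_{n-1}$ and $p_n$.
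\item For each $n$, the identity projects $\bb U_n\times\prod_{m\ge n}(\bb C_m\times\bb T_m)$ onto $\bb U$.
\item Let $\chi<\mu$. If $\bb C_0$ is $\chi$-closed, then so are $\bb U$ and the quotient of $\hat{\bb U}$ by a $\bb U$-generic filter. If $\bb C_0$ is $\chi$-directed closed, then so is $\bb U$.
\item If $G$ is $\bb U_{n+1}$-generic, then $\bb U_{n+2}/G$ is a projection of $\bb C_{n+1}\times\bb T$, where $\bb T\in N[G]$ is $p_n$-directed closed of size $p_{n+1}$. The quotient of this projection is $p_{n-1}$-closed in $N[\bb U_{n+2}]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lower bounds are given by names for unions, and the chain conditions follow from the $\Delta$-system lemma. For the projections, replace a term $t'(\xi)$ by the term which equals $t'(\xi)$ if that extends $t(\xi)$, and equals $t(\xi)$ otherwise. In (4), $\bb T$ is $\bb T_{n+1}$ with its names evaluated partially by $G$.

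In (3) and (4), the quotient is equivalent to the set of $t$ such that $(1,t)$ is in the generic filter, with the term order. A short decreasing sequence in it lies in $N$ in case (3). It lies in $N[G]$ in case (4), by Easton's lemma at $p_{n-1}$. Its union is a greatest lower bound, and so it is again in the generic filter.
\end{proof}

A \emph{stack up to $\mu$} is the product $\bb Z$ of a well-ordered sequence of units with the following properties. Each unit starts at or above the supremum of the earlier ports, all but possibly the first are ordinary, and the ports are cofinal in $\mu$. Finally, the length of the sequence and all the bases have a common bound below $\mu$. Let $\hat{\bb Z}$ be the product of the covers.

A \emph{cut} is a member $\chi=p_n$ of one of the ports which exceeds this bound. At a cut, $\hat{\bb Z}$ is the product of a $\chi$-Knaster poset and a $\chi$-directed closed poset. The Knaster part consists of the earlier covers, of $\prod_{m\le n}(\bb C_m\times\bb T_m)\times\bb C_{n+1}$, and of the posets $\bb C_0$ of the later units.

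\begin{theorem}\label{regular}
Let $\bb U$ be a unit from $\mu$ to $p$, let $\bb E$ be a finite product of Cohen posets, and let $\bb D$ be $(\sup p)^+$-closed. Suppose that either $\bb U$ is ordinary and $\bb Z$ is a stack up to $\mu$, or $\bb Z$ is trivial and $\bb E$ has no factor at a cardinal below $\mu$. Let
\[
N[\bb Z\times\bb U\times\bb E]\subseteq W\subseteq N[\bb Z\times\bb U\times\bb E\times\bb D].
\]
Then in $W$, every Boolean tree of height $p_n$ and width $p_{n-1}$, with a centering of size less than $p_{n-1}$, has a thread.
\end{theorem}

\begin{proof}
Put $\lambda=p_n$ and $\theta=p_{n-1}$.

\emph{Reductions.} Passing to the subalgebra generated by the values $[t<t']$, we code the tree and its centering by a subset of $\lambda$. By Easton's lemma at $p_{n+1}$, this set lies in $N[\bb Z\times\bb U_{n+2}\times\bb C_{n+2}\times\bb E]$. We may replace $\bb Z$ by $\hat{\bb Z}$, because the quotient has size less than $\lambda$, so any thread it adds has an unbounded part in the smaller model. We absorb into $N$ the poset $\bb C_{n+2}$ and the factors of $\bb E$ at cardinals $\ge\lambda$. They are $\lambda$-directed closed, so this changes neither the supercompactness of $\lambda$ nor the remaining posets. Thus assume
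\[
W=N[\hat{\bb Z}\times\bb U_{n+2}\times\bb E_0\times\bb E_1],
\]
where the factors of $\bb E_0$ are at cardinals below $\theta$ and those of $\bb E_1$ at cardinals in $[\theta,\lambda)$. By Corollary \ref{wide}, it suffices to find an embedding which is $(\lambda,\nu,\theta)$-tame for all infinite $\nu<\theta$.

\emph{Lifting.} Take a $p_{n+1}$-supercompactness embedding $j:N\to M$ with critical point $\lambda$ and $\Lambda=j(f_n)(\lambda)\ge p_{n+1}$. Separating the Cohen coordinates in the range of $j$ from the others, write
\[
j(\bb C_n\times\bb E_0)\cong\bb C_n\times\bb E_0\times\bb K_0,\qquad
j(\bb C_{n+1}\times\bb E_1)\cong\bb C_{n+1}\times\bb E_1\times\bb K_1 .
\]
Put $\bb K=\bb K_0\times\bb K_1$. Let $G$ be the $\bb U_{n+1}$-generic filter, let $\bb T$ be as in Lemma \ref{unit}(4), and let $\bb X_0$ be the quotient mentioned there.

In $M[G]$, the poset $j(\bb U_{n+1})/G$ is a projection of the product of three posets. They are the new part of $j(\bb C_n)$, the collapse $\Col(\theta,\Lambda)$ at coordinate $\lambda$, and a $\theta$-closed term poset $\bb T^*$ for the later coordinates. Fix in $M[G]$ a forcing equivalence between $\Col(\theta,\Lambda)$ and $\bb T\times\Col(\theta,\Lambda)$. Through it, any $j(\bb U_{n+1})/G$-generic extension of $M[G]$ contains a $\bb T$-generic filter $H$, and hence a lower bound for $j[H]$ in the $j(\lambda)$-directed closed poset $j(\bb T)$. Let $\bb T^{**}\in M[G]$ be the term poset for $j(\bb T)$ below such a master condition. Put
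\[
\bb X=\bb X_0\times\Col(\theta,\Lambda)\times\bb T^*\times\bb T^{**}.
\]
This poset is $\theta$-closed in $N[\bb U_{n+2}]$.

Force with $\bb K\times\bb X$ over $W$. The factor $\bb X_0$ gives a $\bb T$-generic $H$ with $W\subseteq N[G*H][\hat{\bb Z}\times\bb C_{n+1}\times\bb E_0\times\bb E_1]$. Together with $H$ and $\bb K_0$, the other factors of $\bb X$ give an $M$-generic filter for $j(\bb U_{n+1}*\dot{\bb T})$ which contains $j[G*H]$. It is mutually generic with the filter for $\hat{\bb Z}\times j(\bb C_{n+1}\times\bb E_0\times\bb E_1)$ obtained from $\bb K$. So $j$ lifts, and we restrict it to $W$.

\emph{Tameness.} We check the assumptions of Lemma \ref{tame}. Assumption (a) follows from Easton's lemma at $\lambda$, since $\bb T_{n+1}$ is $\lambda$-closed and all the other posets making up $W[\bb K]$ are $\lambda$-Knaster in $N$.

If $n>0$, let $\chi=\theta$. If $n=0$, let $\chi<\mu$ be a large cut of $\bb Z$ or, when $\bb Z$ is trivial, a large regular cardinal for which $\bb C_0$ is $\chi$-Knaster. Write $\hat{\bb Z}=\bb Z_0\times\bb Z_1$, with $\bb Z_0$ $\chi$-Knaster and $\bb Z_1$ $\chi$-closed; for $n>0$ take $\bb Z_1$ trivial. In $N$,
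\begin{align*}
&\bb U_n\times\bb C_n\times\bb Z_0\times\bb E_0\times\bb K_0&&\text{is $\chi$-c.c.,}\\
&\bb Z_1\times\bb T_n\times\bb C_{n+1}\times\bb T_{n+1}\times\bb E_1\times\bb K_1&&\text{is $\chi$-closed.}
\end{align*}
Let $N'=N[\bb Z_1\times\bb U_{n+2}\times\bb E_1\times\bb K_1]$. By Easton's lemma, $W[\bb K]$ is a $\chi$-c.c.\ extension of $N'$, and $N'$ has the same ${<}\chi$-sequences as $N[\bb U_n\times\bb C_n]$. So $\bb X$ is $\chi$-closed in $N'$, which gives (c).

It follows that $\bb X\times\bb X$ adds no ${<}\chi$-sequences over $W[\bb K]$. This is (b) for $n>0$. For $n=0$ it holds for arbitrarily large $\chi<\mu$, so no $\mu$-sequences are added, as $\mu$ is singular. Finally, $2^{p_{n-2}}\ge\lambda$ in $N'$, and the least $\rho$ with $2^\rho\ge\lambda$ in $N'$ witnesses (d).
\end{proof}

\begin{theorem}\label{singular}
Let $\bb Z$ be a stack up to $\mu$, and put $\tau=\cf(\mu)$ and $\lambda=\mu^+$. Let $\bb E$ be a finite product of Cohen posets at cardinals below $\mu$, with $\hat{\bb Z}\times\bb E$ $\tau^+$-closed, and let $\bb D$ be $\lambda$-directed closed. Suppose that $N[\bb Z\times\bb E]\subseteq W$ and that $N[\bb Z\times\bb E\times\bb D]$ is a $\tau^+$-closed extension of $W$.

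In $W$, let $T$ be a Boolean tree of height $\lambda$ and width $\mu$ with a $\mu$-centering. If the centering has size less than $\mu$, or if $T$ has a narrow subsystem, then $T$ has a thread.
\end{theorem}

\begin{proof}
Let $\bb Q=\hat{\bb Z}\times\bb E\times\bb D$ and $W'=N[\bb Q]\supseteq W$. No $\tau$-sequences are added to $N$, so $\mu^{<\tau}=\mu$ in all these models, and the centering is a $\mu$-centering in $W'$. By Easton's lemma at the cuts, $\mu$ and $\lambda$ are preserved.

We first find a thread in $W'$. Choose a unit of $\bb Z$, with port $p$, and $n\ge3$ such that $\nu=p_{n-3}$ is a cut above $\tau$ and above the cardinals at which $\bb E$ has factors. Such $\nu$ are unbounded in $\mu$. Write
\[
\bb Q=\bb Q_0\times\bb C_{n+1}\times\bb T_n\times\bb Q_1,
\]
where $\bb Q_1$ is $p_n$-directed closed and $\bb Q_0$ is the Knaster part at the cut $p_{n-1}$, including $\bb E$. Thus $\bb Q_0$ is a product of a poset of size less than $p_n$ and Cohen posets at cardinals below $p_{n-1}$.

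In $N[\bb Q_1]$ take a $\lambda$-supercompactness embedding $j$ with critical point $p_n$. Then $j(\bb Q_0)\cong\bb Q_0\times\bb K$, where $\bb K$ is a $p_{n-1}$-Knaster product of Cohen posets. Also $j(\bb C_{n+1}\times\bb T_n)\cong\bb C_{n+1}\times\bb T_n\times\bb X$, where $\bb X$ is $p_{n-1}$-closed. So $\bb K\times\bb X$ lifts $j$ to $W'$, and it is $\tau^+$-closed in $W'$.

By Easton's lemma, Lemma \ref{tame} applies with $N'=N[\bb C_{n+1}\times\bb T_n\times\bb Q_1]$, $\chi=p_{n-1}$, $w=\nu$ and $\rho=p_{n-2}$. Here $\rho$ is a cardinal in $W'[\bb K]$, by Easton's lemma at $\rho$. Thus $j$ is $(\lambda,\nu,\nu)$-tame. Lemma \ref{narrow} and Corollary \ref{narrowthread} give a thread in $W'$.

The model $W'$ is the extension of $W$ by the product of a $\tau^+$-closed poset and the quotient of $\hat{\bb Z}$. Given $\nu<\mu$, take a large cut $\chi>\nu$. The quotient is the product of its restriction $\bb X'$ to the term posets in the Knaster part and its restriction to the other term posets. Both are $\tau^+$-closed, as in Lemma \ref{unit}(3), and $|\bb X'|<\mu$. All $\nu$-sequences of $W'$ lie in the extension of $N$ by the Knaster part, hence in $W[\bb X']$. So Lemma \ref{transfer} gives a thread in $W$.
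\end{proof}

\section{Preparation}

Let $V_0$ satisfy the hypothesis of Theorem \ref{main}. An extendible cardinal is a limit of supercompact cardinals. We also need the following characterization.

\begin{theorem}[Tsaprounis \cite{Ts}]\label{ext}
If $\kappa$ is extendible, then for every $\zeta\ge\kappa$ there is $j:V_0\to M_0$ with critical point $\kappa$ such that $j(\kappa)>\zeta$, ${}^\zeta M_0\subseteq M_0$, and $M_0$ contains all sets of rank less than $j(\kappa)$.
\end{theorem}

We force with an Easton support iteration of length $\kappa$. It acts at those $\alpha<\kappa$ which in $V_0$ are Mahlo limits of supercompact cardinals, in two steps.
\begin{enumerate}
\item Make the first $\alpha$ supercompact cardinals above $\alpha$ indestructible, by an $\alpha^+$-directed closed iteration of Laver's forcing \cite{La}. Call the resulting model $N_\alpha$. Divide these cardinals into consecutive ports $p^\xi$ ($\xi<\alpha$), and for $\xi\ge1$ let $\mu_\xi$ be the supremum of the ports before $p^\xi$.
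\item Choose generically an ordinal $\eta<\alpha$ which is zero or a limit. Force with $\prod_{1\le\xi\le\eta}\bb U^\xi$, where $\bb U^\xi$ is the ordinary unit of $N_\alpha$ from $\mu_\xi$ to $p^\xi$ with base $p^0_1$. We call $\alpha$ an \emph{$\eta$-point}.
\end{enumerate}
Let $V$ be the final model; $\kappa$ is inaccessible in it. The forcing at $\alpha$ is $\alpha$-directed closed, and the rest of the iteration is directed closed beyond its size. So $V$ and $N_\alpha$ have the same $\alpha$-sequences. If $\alpha$ is a $0$-point, its port $p^0$ remains a port in $V$ and in all later $N_{\alpha'}$. We call such ports \emph{standard}. By genericity they are unbounded in $\kappa$.

Let $\alpha$ be an $\eta$-point with $\eta>0$. Put $\theta_i=p_0^{i+1}$ for $i<\eta$, and $\epsilon=p^\eta_0$. We add a superscript $\alpha$ when needed. For limit $\delta\le\eta$ we have $\sup_{i<\delta}\theta_i=\mu_\delta$. Two further units connect these cardinals to standard ports.
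\begin{itemize}
\item For a standard port $p$ below $\alpha$, the \emph{link} $\bb L_\alpha(p)$ is the ordinary unit of $N_\alpha$ from $\sup p$ to $p^0$ with base $p_1$. Its size is less than $\theta_0$.
\item Let $\bar p$ be the least standard port above $\alpha$. The \emph{bridge} $\bb B_\alpha$ is the unit of $V$ from $\mu_{\eta+1}$ to $\bar p$ with $\bb C_0=\Add(p^\eta_1,\bar p_0)^{N_\alpha}$.
\end{itemize}
For $1\le\xi\le\eta+1$, let $\bb Z_\xi=\prod_{1\le\xi'<\xi}\bb U^{\xi'}$.

\begin{lemma}\label{bridge}\
\begin{enumerate}
\item The poset $\bb C_0$ of the bridge meets the requirements for a unit of $V$.
\item For $1\le\xi\le\eta+1$, the model $N_\alpha$ contains a Cohen poset $\bb E_\xi$ at a cardinal in $(\alpha,\mu_\xi)$ and a $\mu_\xi^+$-directed closed $\bb D_\xi$ such that $N_\alpha[\bb Z_\xi\times\bb E_\xi]\subseteq V[\bb B_\alpha]$, and $N_\alpha[\bb Z_\xi\times\bb E_\xi\times\bb D_\xi]$ is an $\alpha$-closed extension of $V[\bb B_\alpha]$.
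\item In $V$ we have $\theta_i^{<\alpha}=\theta_i$ and $2^{\theta_i}\le\epsilon=\epsilon^\alpha$. The bridge adds no $\epsilon$-sequences.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The poset is $\alpha$-directed closed in $V$. Let $\chi=p^\eta_m$ with $m\ge2$. By Easton's lemma, $p^\eta_1$ and $\chi$ are regular in $V$, and sets of fewer than $\chi$ ordinals are covered by such sets from $N_\alpha$. Given $\chi$ conditions, press down on the points of cofinality $p_1^\eta$. We get $\chi$ conditions whose domains meet pairwise inside one set in $N_\alpha$ of size less than $\chi$. Since $\chi$ is inaccessible in $N_\alpha$, $\chi$ many of them agree on that set.

(2) First pass to the cover of the bridge. Its part other than $\bb C_0$, preceded by the tail of the preparation, is $\mu_{\eta+1}^+$-directed closed in $N_\alpha[\bb Z_{\eta+1}]$. Next pass to the term poset of this two-step iteration over $N_\alpha$. Finally pass to the covers of the $\bb U^{\xi'}$ with $\xi'\ge\xi$.

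The first and third quotients are $\alpha$-closed by Lemma \ref{unit}(3). For the second, a short decreasing sequence of terms with values in the generic filter lies in $N_\alpha$. Its values have a lower bound in the filter, and we can name this bound by a term which is always a lower bound.

If $\xi\le\eta$, let $\bb E_\xi$ be the product of the posets $\bb C_0$ of the $\bb U^{\xi'}$ with $\xi'\ge\xi$. If $\xi=\eta+1$, let it be the poset $\bb C_0$ of the bridge. The remaining factors form $\bb D_\xi$.

(3) The cardinals $\theta_i$ and $\epsilon$ are inaccessible in $N_\alpha$. By Easton's lemma at $p_1^{i+1}$, the subsets of $\theta_i$ are added by a $p_1^{i+1}$-c.c.\ poset of size $\epsilon$. By (2) and Easton's lemma at $p^\eta_1$, the $\epsilon$-sequences of $V[\bb B_\alpha]$ lie in $N_\alpha[\bb Z_{\eta+1}]\subseteq V$.
\end{proof}

\begin{definition}[Stage]
A \emph{stage} is a pair $(W,p)$ such that:
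\begin{enumerate}
\item $p$ is a standard port, and $W=V[\bb P\times\bb U]$, where $\bb U$ is a unit of $V$ to $p$ and $|\bb P|<p_0$.
\item In $W$, every regular cardinal in $[\aleph_2,p_0]$ has the tree property.
\end{enumerate}
A stage $(W',p')$ \emph{extends} $(W,p)$ if $W\subseteq W'$, $p_0\le p'_0$, and the two models have the same subsets of $p_0$.
\end{definition}

\begin{lemma}\label{steps}\
\begin{enumerate}
\item Some forcing in $V_\kappa$ produces a stage.
\item Let $(W,p)$ be a stage, $p'$ a higher standard port, and $\bb U'$ the ordinary unit of $V$ from $\sup p$ to $p'$ with base $p_1$. Then $(W[\bb U'],p')$ is a stage extending $(W,p)$.
\item Let $(W,p)$ be a stage and $\alpha>\sup p$ an $\eta$-point, where $0<\eta<p_0$. Then $(W[\bb L_\alpha(p)\times\bb B_\alpha],\bar p)$ is a stage extending $(W,p)$.
\item Let $\alpha$ be an $\eta$-point and $\delta\le\eta$ a nonzero limit. Let $R\in V$ be a complete algebra of size at most $\epsilon$, with a $\mu_\delta$-centering by $\alpha$-complete filters. Suppose that in $V$, for all $c\ne0$, every $R\res c$-tree of height $\mu_\delta^+$ and width $\mu_\delta$ has a narrow subsystem. Then $R\times\bb B_\alpha$ forces the tree property at all regular cardinals in $[\mu_\delta^+,\bar p_0]$.
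\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{unit}(1), the regular cardinals to be considered are members of ports and successors of the singular cardinals at which units start. In each use of Theorem \ref{regular} or \ref{singular}, the factors not covered by the theorem supply the Boolean algebra. In (1)--(3) this is the completion of a small poset, centered by the principal filters of its conditions. If the poset has size less than $\mu$, this is a $\mu$-centering.

(1) Take a standard port with supremum $\mu$, and an ordinary unit $\bb U$ from $\mu$ to a higher standard port $p$. In $V[\Col(\omega,\mu)\times\bb U]$ we have $p_0=\aleph_2$, and Theorem \ref{regular} applies with $\bb Z$ trivial.

(2) Write $W=V[\bb P\times\bb U]$ and $\mu=\sup p$. The cover of $\bb U'$ is the product of a Cohen poset $\bb E$ at $p_1$ and a $\mu^+$-directed closed $\bb D$, and its quotient is $\omega_1$-closed. By Easton's lemma at $p_1$, no subset of $p_0$ is added. Take $N=V$, and let $\bb P$ supply the algebra. Theorem \ref{regular} for $\bb U$, with $\bb Z$ trivial, handles $p_n$ for $n\ge1$. Theorem \ref{singular} for the stack $\bb U$ handles $\mu^+$. Theorem \ref{regular} for $\bb U'$, over the stack $\bb U$, handles $p_0'$.

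(3) Put $\bb L=\bb L_\alpha(p)$. Up to $\mu^+$, the argument for (2) applies with $\bb L\times\bb B_\alpha$ in place of $\bb U'$, since $V$ and $N_\alpha$ have the same $\alpha$-sequences. Above $\mu^+$ take $N=N_\alpha$, and use Lemma \ref{bridge}(2). Its quotients remain $p_1$-closed after forcing with $\bb L$, and each $\cf(\mu_\xi)$ is below $p_1$.
\begin{itemize}
\item For $p^0_n$, apply Theorem \ref{regular} to $\bb L$ over the stack $\bb U$, with $\bb E_1$ and $\bb D_1$.
\item For $\mu_\xi^+$ with $1\le\xi\le\eta+1$, apply Theorem \ref{singular} to the stack $\bb L\times\bb Z_\xi$, with $\bb E_\xi$ and $\bb D_\xi$.
\item For $p^\xi_n$ with $1\le\xi\le\eta$, apply Theorem \ref{regular} to $\bb U^\xi$ over $\bb L\times\bb Z_\xi$, with $\bb E_{\xi+1}$ and $\bb D_{\xi+1}$.
\end{itemize}
The algebra comes from $\bb P$ in the first case and from $\bb P\times\bb U$ in the others. For $\bar p_0$, apply Theorem \ref{regular} to $\bb B_\alpha$ with $N=V$ and $\bb Z$ trivial, the algebra coming from $\bb P\times\bb U\times\bb L$.

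(4) By Lemma \ref{bridge}(3), the bridge adds no subsets of $R$ and no Boolean trees of height $\mu_\delta^+$ over any $R\res c$. Argue as in (3) for $\xi\ge\delta$ and for $\bar p_0$, omitting $\bb L$ and using the algebras $R\res c$, centered by the filters containing $c$. These centerings have size at most $\mu_\delta$. This is small enough except at $\mu_\delta^+$, where we use the narrow subsystems.
\end{proof}

\begin{lemma}\label{embed}
Let $\eta<\kappa$ be a nonzero limit. In a generic extension there are models $V^+\supseteq V$ and $M^+\supseteq M$, and an elementary $j:V^+\to M^+$ with critical point $\kappa$, such that:
\begin{enumerate}
\item $j$ maps $V$ elementarily into $M$, and $\kappa$ is an $\eta$-point of $M$.
\item $M$ and $M^+$ have the same sets of rank less than $j(\kappa)$.
\item With $\epsilon=\epsilon^\kappa$, the set $\mathcal H=H(\epsilon^+)$ is the same in $V^+$ and $M$, and $j\res\mathcal H\in M^+$.
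\end{enumerate}
\end{lemma}

\begin{proof}
Let $V=V_0[G]$. Apply Theorem \ref{ext} with a strong limit $\zeta$ above the supremum of the first $\kappa$ supercompact cardinals beyond $\kappa$. In $M_0$ these cardinals are supercompact up to the supercompact $j(\kappa)$, hence supercompact. So the iteration of $M_0$ acts at $\kappa$ by a poset $\bb Q$ of size less than $\zeta$, and $\bb Q$ is $\kappa$-directed closed in $V$.

Let $g$ be $\bb Q$-generic over $V$ and choose $\eta$. Put $V^+=V[g]$. Forcing with the rest of the iteration lifts $j$ to $j:V\to M$, with $g\in M$. The set $j[g]\in M$ is directed and has size less than $j(\kappa)$. Forcing with $j(\bb Q)$ below a lower bound for it lifts $j$ to $V^+$, and (2) holds by closure. The model $M_0[G*g]$ is closed under $\zeta$-sequences in $V^+$, the later forcing is closed beyond $|\mathcal H|$, and $j\res\zeta\in M_0$. This gives (3).
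\end{proof}

\section{Main Forcing Notion}

\begin{definition}
A \emph{history} is a complete Boolean algebra $\bb H$ with a name $\dot p$, both in $V_\kappa$, such that $\bb H$ forces $(V[\dot G],\dot p)$ to be a stage. An \emph{arrow} $\iota:\bb H\to\bb H'$ is a complete homomorphism such that $\bb H'$ forces its stage to extend the stage of $\iota^{-1}[\dot G]$.
\end{definition}

Fix a nonzero limit $\eta<\kappa$ and a history $\bb A_{-1}$ which forces $\eta<\dot p_0$. Fix also a \emph{strategy} $\Sigma\in V$. This is a function which assigns, to each $i<\eta$ and each arrow $\bb A_{-1}\to\bb H$, an injective arrow $\bb H\to\bb H^+$. We call $\bb H^+$ an \emph{$i$-th response}. The goal of this section is the following.

\begin{theorem}[Limit theorem]\label{limit}
There is an injective arrow $\bb A_{-1}\to\bb H$ with the following property. For every generic $G\subseteq\bb H$ and every $i<\eta$, there is a generic filter $G'$ on an $i$-th response such that $G$ and $G'$ induce the same filter on $\bb A_{-1}$, and the stage of $G$ extends the stage of $G'$.
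\end{theorem}

The forcing is modelled on the diagonal forcings of Gitik and Sharon \cite{GS} and Sinapova \cite{Si}. We present it as an inverse limit of Boolean algebras. The bonding homomorphisms take the place of both the supercompactness measures and the guiding generics.

We define \emph{towers} at the $\eta$-points $\alpha$ with $\bb A_{-1}\in V_\alpha$, by recursion on $\alpha$. A tower $v$ at $\beta$ has a length $o\le\eta$, a complete algebra $\bb R_v$, and complete homomorphisms $\iota^v_k:\bb A^\beta_k\to\bb R_v$ for $-1\le k<o$, where $\bb A^\beta_{-1}=\bb A_{-1}$. It must satisfy
\begin{equation}\label{good}
\begin{gathered}
\bb H_v=\RO(\bb R_v\times\bb B_\beta)\text{ is a history with port }\bar p,\\
\text{and each }\iota_k^v\text{ is an arrow into it.}
\end{gathered}
\end{equation}
If $o<\eta$, let $\bb H^+_v$ be the response of $\Sigma$ to $o$ and $\iota^v_{-1}$. We regard $\bb R_v\subseteq\bb H_v\subseteq\bb H_v^+$ as complete subalgebras.

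Suppose that the towers below $\alpha$ are defined. For $0\le i<\eta$, let $X^\alpha_i$ be the set of pairs $(v,e)$ such that:
\begin{itemize}
\item $v$ is a tower of length $i$ at some $\beta<\alpha$, and $v$ and the history $\bb H_v^+$ are in $V_\alpha$.
\item $e:\theta_i^\beta\to\theta_i^\alpha$, and $e[\theta^\beta_k]\subseteq\theta^\alpha_k$ for all $k<i$.
\end{itemize}
Let $\bb A^\alpha_i=\prod_{(v,e)\in X_i^\alpha}\bb H^+_v$. A generic filter for this algebra selects a pair $(v,e)$ and a generic filter for $\bb H_v^+$. So it is a history if $X_i^\alpha\ne\emptyset$. For $-1\le k<i$ define $\pi_{ki}:\bb A^\alpha_k\to\bb A^\alpha_i$ by
\[
\pi_{ki}(a)(v,e)=\iota^v_k(e^*a),\qquad\text{where }(e^*a)(v',e')=a(v',e\circ e'),
\]
and $e^*a=a$ for $k=-1$. By \eqref{good} these maps are arrows.

\begin{definition}[Main forcing]
A \emph{tower of length $o$ at $\alpha$} is a pair $u=(\alpha,\langle h_i:i<o\rangle)$ whose proper initial segments are towers and which satisfies \eqref{good}, with the following algebras and maps. We write $\bb R_i$ and $\iota_k^i$ for those of the initial segment of length $i$.
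\begin{enumerate}
\item[(a)] If $o=i+1$ with $i\ge-1$, then $\bb R_o=\RO(\bb A^\alpha_i*\bb L_\alpha(\dot p))$. The map $\iota^o_i$ is the inclusion, and $\iota^o_k=\pi_{ki}$ for $k<i$. If $i\ge0$, we require $h_i:\bb R_{i+1}\to\bb R_i$ to be an $\alpha$-complete homomorphism with $h_i\circ\iota_k^{i+1}=\iota^i_k$ for all $k<i$.
\item[(b)] If $o$ is a nonzero limit, then $\bb R_o$ is the inverse limit of the $\bb R_i$ for $i<o$, under the maps $h_{li}:\bb R_l\to\bb R_i$ generated by the $h_i$ and by the projections at earlier limits. The element $\iota^o_k(a)$ is the coherent sequence whose $i$-th term is $\iota^i_k(a)$ for $i>k$.
\end{enumerate}
\end{definition}

By induction, $\iota^v_k\circ\pi_{-1,k}=\iota^v_{-1}$ for every tower $v$. The next lemma justifies clause (b) and replaces the usual Prikry lemma.

\begin{lemma}\label{prikry}
Let $\delta\le\eta$ be a nonzero limit, and suppose that all proper initial segments of $(\alpha,\langle h_i:i<\delta\rangle)$ are towers.
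\begin{enumerate}
\item $\bb R_\delta$ is complete and the projections $h_{\delta i}$ are $\alpha$-complete. If $\mathcal X=\bigcup_{l<\delta}\mathcal X_l\subseteq\bb R_\delta$ is an increasing union and $y_l=\bigvee h_{\delta l}[\mathcal X_l]$, then
\begin{equation}\label{join}
h_{\delta i}\Big(\bigvee\mathcal X\Big)=\bigvee_{i\le l<\delta}h_{li}(y_l),
\end{equation}
and the terms on the right increase with $l$.
\item Each $\iota^\delta_k$ is complete.
\item If $G\subseteq\bb R_\delta$ is generic and $(W,p)$ is the stage it induces through $\iota_k^\delta$, then $V[G]$ and $W$ have the same subsets of $p_0$.
\item $|\bb R_\delta|\le\epsilon$, and $\bb R_\delta$ has a $\mu_\delta$-centering by $\alpha$-complete filters.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $y_i\le h_{li}(y_l)$ for $i\le l$, so the terms increase. As $\delta<\alpha$ and the $h_{li}$ are $\alpha$-complete, the right sides of \eqref{join} form a coherent sequence. This sequence bounds $\mathcal X$. It is the least bound, since any bound $c$ satisfies $y_l\le h_{\delta l}(c)$. For the same reason, joins of fewer than $\alpha$ elements are computed coordinatewise.

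(2) Let $A$ be a maximal antichain of $\bb A^\alpha_k$, and let $0\ne c\in\bb R_\delta$. Choose $i>k$ with $h_{\delta i}(c)\ne0$. Then $h_{\delta i}(c)$ meets $\iota^i_k(a)$ for some $a\in A$, so $c$ meets $\iota_k^\delta(a)$.

(3) Suppose $0\ne c\le\iota^\delta_k(a)$, where $a$ forces $\dot p_0=\sigma$. Note that $\sigma<\alpha$. Represent a name for a subset of $\sigma$ by its Boolean values $\langle z_\xi:\xi<\sigma\rangle$. Choose $i>k$ with $h_{\delta i}(c)\ne0$. By \eqref{good} for length $i$, there are $a_\xi\in\bb A^\alpha_k$ with
\[
h_{\delta i}(c)\wedge\bigwedge_{\xi<\sigma}\big(h_{\delta i}(z_\xi)\leftrightarrow\iota^i_k(a_\xi)\big)\ne0 .
\]
By $\alpha$-completeness this is the image of $c\wedge\bigwedge_\xi(z_\xi\leftrightarrow\iota_k^\delta(a_\xi))$. So the latter is a nonzero condition, and it forces the set into $W$.

(4) By Lemma \ref{bridge}(3), $|X_i^\alpha|\le\theta_i$. So $\bb R_{i+1}$ has a dense set $S_i$ of size at most $\theta_i$, and $|\bb R_{i+1}|\le\epsilon$. Hence $|\bb R_\delta|\le\epsilon$. For $s\in S_i$ put $F_s=\{c:h_{\delta,i+1}(c)\ge s\}$. These $\alpha$-complete filters cover $\bb R_\delta\setminus\{0\}$. If $c\notin F_s$, then any $r\in S_i$ below $s\wedge-h_{\delta,i+1}(c)$ has $F_s\cup\{-c\}\subseteq F_r$. It remains to group the $S_i$ into $\cf(\delta)$ bounded unions.
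\end{proof}

We now construct a tower. The homomorphisms are obtained by deciding all values of $j$ with one condition, an idea from Foreman and Woodin \cite{FW}.

\begin{lemma}\label{exist}
There is a tower of length $\eta$.
\end{lemma}

\begin{proof}
Take $j$, $M$ and $\mathcal H$ from Lemma \ref{embed}. By elementarity it suffices to build a tower of length $\eta$ at $\kappa$ in $M$, for the strategy $j(\Sigma)$. All our lemmas hold in $M$, and the towers of $M$ below $\kappa$ are exactly the towers of $V$. We drop the superscript $\kappa$. The recursion takes place in $M^+$. The sets $X_i$, the algebras $\bb R_i$ and the sequences of homomorphisms all belong to $\mathcal H$, so they are in $M$ and in the domain of $j$. For length $0$, \eqref{good} is Lemma \ref{steps}(3).

\emph{Successor step.} Let $u$ be the tower of length $i$. Then
\[
x_i=(u,j\res\theta_i)\in j(X_i).
\]
In particular $X_i\ne\emptyset$, and \eqref{good} for length $i+1$ follows from Lemma \ref{steps}(3). We have to define $h_i$.

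Let $[x_i]\in j(\bb R_{i+1})$ be the condition which selects $x_i$, and put $\bb J_i=j(\bb R_{i+1})\res[x_i]$. It contains $\bb R_i=\bb R_u$ as a complete subalgebra. We claim that
\begin{equation}\label{nonew}
\bb J_i\text{ adds no subsets of }\epsilon\text{ over the extension by }\bb R_i.
\end{equation}
Indeed, consider $\bb R_{i+1}$ below any $(v,e)\in X_i$, with $v$ at $\beta$. Over $\bb R_v$ it consists of the bridge at $\beta$, the response, and a link. The bridge adds no subsets of $\epsilon^\beta$, by Lemma \ref{bridge}(3) and $|\bb R_v|\le\epsilon^\beta$. The response adds none because it is an arrow, and the link adds none by Lemma \ref{steps}(3). This fact is expressible in $\mathcal H$, and applying $j$ gives \eqref{nonew}.

Since $|\bb R_{i+1}|\le\epsilon$, densely many conditions of $\bb J_i$ force the set $\{c\in\bb R_{i+1}:j(c)\wedge[x_i]\in\dot G\}$ to equal a specific $\bb R_i$-name. Take a maximal family of such conditions with pairwise disjoint projections to $\bb R_i$. Let $b$ be its join, and mix the names. Then $b$ meets every nonzero element of $\bb R_i$, and for each $c\in\bb R_{i+1}$ there is a unique $h_i(c)\in\bb R_i$ with
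\begin{equation}\label{defh}
b\wedge j(c)=b\wedge h_i(c).
\end{equation}
As $\crit(j)=\kappa$, the map $h_i$ is a $\kappa$-complete homomorphism.

Let $k<i$, $a\in\bb A_k$ and $e=j\res\theta_i$. If $k\ge0$, then $(v',e\circ e')=j(v',e')$ for every $(v',e')\in X_k$, and $j$ fixes the values of $a$. So $e^*j(a)=a$, and this is also true for $k=-1$. Hence $j(\pi_{ki}(a))(x_i)=\iota^i_k(a)$. By \eqref{defh}, $h_i\circ\iota_k^{i+1}=\iota_k^i$.

\emph{Limit step.} Let $\delta\le\eta$ be a nonzero limit. We must verify \eqref{good}.

Given $0\ne c\in\bb R_\delta$, $\xi<\mu_\delta$ and $\beta<\kappa$, choose $i$ with $\xi<\theta_i$ and $h_{\delta i}(c)\ne0$. Let $a\in\bb A_i$ say that the selected pair $(v,e)$ has $\xi$ in the range of $e$, and that $v$ is a tower at a point above $\beta$. Then $j(a)\ge[x_i]$, so $h_{\delta i}(\iota_i^\delta(a))=h_i(a)=1$, and $c$ meets $\iota^\delta_i(a)$.

So in the extension, the $\delta$ selected towers are cofinal in $\kappa$, and $\mu_\delta$ is the union of $\delta$ sets of size less than $\kappa$. Thus there is no regular cardinal in $[\kappa,\mu_\delta^+)$. By Lemmas \ref{prikry}(3) and \ref{bridge}(3), $\bb R_\delta\times\bb B_\kappa$ adds no subsets of $p_0$ to any of the induced stages $(W,p)$. Hence it forces the tree property at all regular cardinals in $[\aleph_2,\kappa)$. By Lemmas \ref{prikry}(4) and \ref{steps}(4), only the following claim remains.

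\begin{claim}
Let $\lambda=\mu_\delta^+$ and $0\ne c\in\bb R_\delta$. Every $\bb R_\delta\res c$-tree $T\in M$ of height $\lambda$ and width $\mu_\delta$ has a narrow subsystem.
\end{claim}

\begin{proof}
We have $T\in\mathcal H$ and $j\res\lambda\in M^+$. Let $t^*$ be a node of $j(T)$ on level $\sup j[\lambda]$, and write $h^*_{lk}=j(h_{lk})$. For $\gamma<\lambda$ and $l<\delta$ put
\[
y_{\gamma l}=\bigvee_{\xi<j(\theta_l)}h^*_{\delta l}\big([(j(\gamma),\xi)<t^*]\big).
\]
Choose a successor ordinal $i$ with $h_{\delta i}(c)\ne0$, and let $c'=h_{\delta,i+1}(c)$. By \eqref{join}, for each $\gamma$,
\[
j(c')=\bigvee_{i<l<\delta}h^*_{l,i+1}(y_{\gamma l}).
\]
Since $h_i(c')\ne0$, \eqref{defh} shows that $j(c')$ meets $[x_i]$. Let $G\subseteq j(\bb R_{i+1})$ be generic over $M^+$ and contain both. For $\gamma<\lambda$, let $l(\gamma)$ be the least successor $l>i$ with $h^*_{l,i+1}(y_{\gamma l})\in G$.

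By \eqref{nonew}, the function $\gamma\mapsto l(\gamma)$ lies in the extension by $\bb R_i$, which has a dense set of size less than $\lambda$. So it has a constant value $l$ on an unbounded set $I\in M^+$, and $I\in\mathcal H$.

For $\gamma<\gamma'$ in $I$ we have $y_{\gamma l}\wedge y_{\gamma'l}\ne0$, as the image of this meet is in $G$. So there are $\xi,\xi'<j(\theta_l)$ with $h^*_{\delta l}([(j(\gamma),\xi)<(j(\gamma'),\xi')])\ne0$. By elementarity there are $\xi,\xi'<\theta_l$ with $h_{\delta l}([(\gamma,\xi)<(\gamma',\xi')])\ne0$. That is, $(\gamma,\xi)<_s(\gamma',\xi')$ for some $s\in S_{l-1}$. The sets $I$, $S_{l-1}$ and $Y_\gamma=\{\gamma\}\times\theta_l$ give a narrow subsystem.
\end{proof}

This completes the recursion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limit}]
Let $v$ be a tower of length $\eta$, and take $\bb H=\bb H_v$. The arrow $\iota^\eta_{-1}$ is injective, because $h_{\eta0}\circ\iota^\eta_{-1}$ is the inclusion $\iota^0_{-1}$. Through the arrow $\iota_i^\eta$, a generic $G$ selects a pair $(v',e)$ and a generic $G'$ for the $i$-th response $\bb H^+_{v'}$. The filters induced on $\bb A_{-1}$ agree, since $\iota_i^\eta\circ\pi_{-1,i}=\iota^\eta_{-1}$.
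\end{proof}

\section{The Tree Property in the Final Model}

Let $V^*=V[\Col(\omega,{<}\kappa)]$. It contains generic filters for all posets in $V_\kappa$. Let $\mathcal S$ be the collection of stages $(W,p)$ with $W\subseteq V^*$, ordered by extension. We treat $\mathcal S$ as a set by identifying $W$ with its sets of rank less than $\kappa$. By Lemma \ref{steps}, $\mathcal S$ is nonempty, and every stage has extensions with $p_0$ arbitrarily large below $\kappa$.

For each such $W$, the model $V^*$ is a $\Col(\omega,{<}\kappa)$-extension of $W$. By homogeneity, statements of $V^*$ about parameters in $W$ are decided in $W$, uniformly.

For $\mathfrak s=(W,p)$ put $H_{\mathfrak s}=H(p_0)^W$. If $(W',p')$ extends $\mathfrak s$, then $H_{\mathfrak s}=H(p_0)^{W'}$. For sentences of set theory with parameters in $H_{\mathfrak s}$, we define a relation $\Vdash^*$ in $V^*$ by the clauses of Robinson's infinite forcing \cite{Ro}:
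\begin{itemize}
\item For atomic $\psi$, $\mathfrak s\Vdash^*\psi$ if $\psi$ is true.
\item $\mathfrak s\Vdash^*\psi\wedge\psi'$ if $\mathfrak s\Vdash^*\psi$ and $\mathfrak s\Vdash^*\psi'$.
\item $\mathfrak s\Vdash^*\exists y\,\psi(y)$ if $\mathfrak s\Vdash^*\psi(y)$ for some $y\in H_{\mathfrak s}$.
\item $\mathfrak s\Vdash^*\neg\psi$ if no extension of $\mathfrak s$ forces $\psi$.
\end{itemize}
This relation persists to extensions. For each $\psi$, every stage containing its parameters has an extension which \emph{decides} it, that is, forces $\psi$ or $\neg\psi$.

\begin{lemma}\label{decide}
Let $\mathfrak s=(W,p)\in\mathcal S$, let $\eta<p_0$, and let $\langle\psi_i:i<\eta\rangle\in W$ be a sequence of sentences with parameters in $H_{\mathfrak s}$. Then some extension of $\mathfrak s$ decides every $\psi_i$.
\end{lemma}

\begin{proof}
We may assume that $\eta$ is a nonzero limit. Write $W=V[G_0]$, where $G_0$ is generic for a complete algebra $\bb A_{-1}\in V_\kappa$, and fix names $\dot\psi_i$. Restricting to a condition in $G_0$, assume that $\bb A_{-1}$ is a history with port $p$ which forces each $\dot\psi_i$ to be a sentence with parameters in $H(p_0)$.

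We define a strategy in $V$. Let $i<\eta$, let $\iota:\bb A_{-1}\to\bb H$ be an arrow, and let $0\ne b\in\bb H$. Take a generic $G\ni b$ in $V^*$. Its stage has an extension $(V[G'],p')$ which decides the value of $\dot\psi_i$ under $\iota^{-1}[G]$. Here $G'$ is generic for some complete algebra $\bb H'\in V_\kappa$, and $G$ has an $\bb H'$-name $\dot g$.

By homogeneity, some $b'\in G'$ forces all these facts, including that $\dot g$ is $V$-generic and contains $b$. The map $a\mapsto b'\wedge\|a\in\dot g\|$ is then an arrow into $\bb H'\res b'$. It is injective on $\bb H\res b_0$, where $b_0$ is the complement of the join of its kernel, and $0\ne b_0\le b$.

So in $V$, the elements $b_0$ which admit such an arrow are dense. Take a maximal antichain of them, and let the response $\bb H^+$ be the product of the corresponding algebras. It lies in $V_\kappa$, it receives an injective arrow from $\bb H$, and it forces that its stage decides $\dot\psi_i$.

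Apply Theorem \ref{limit} to this strategy. As the resulting arrow is injective, $V^*$ contains a generic filter for its target which induces $G_0$. Its stage extends $\mathfrak s$, and for each $i$ it extends a stage deciding $\psi_i$.
\end{proof}

Let $\mathcal G\subseteq\mathcal S$ be generic over $V^*$, and put
\[
\mathfrak M=\bigcup_{\mathfrak s\in\mathcal G}H_{\mathfrak s}.
\]
This is a transitive set of height $\kappa$. By induction on formulas, $\mathfrak M\models\psi$ if and only if some $\mathfrak s\in\mathcal G$ forces $\psi$. For $(W,p)\in\mathcal G$, genericity and the definition of extension give two further facts. Every element of $W$ of rank less than $\kappa$ is in $\mathfrak M$, and $\mathfrak M$ and $W$ have the same subsets of $p_0$.

\begin{lemma}
$\mathfrak M\models\mathrm{ZFC}$.
\end{lemma}

\begin{proof}
Only Power Set, Separation and Collection need an argument, since the other axioms pass from the $H_{\mathfrak s}$ to their union. Let $a\in H_{\mathfrak s}$, where $\mathfrak s=(W,p)\in\mathcal G$. Then $P(a)\cap\mathfrak M=P(a)^W\in\mathfrak M$.

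Let $\varphi(x)$ be a formula with parameters in $H_{\mathfrak s}$. By Lemma \ref{decide} and genericity, some $\mathfrak s'=(W',p')\in\mathcal G$ extending $\mathfrak s$ decides $\varphi(x)$ for every $x\in a$. Then
\[
\{x\in a:\mathfrak M\models\varphi(x)\}=\{x\in a:\mathfrak s'\Vdash^*\varphi(x)\}.
\]
This set is in $W'$ by homogeneity, hence in $\mathfrak M$. So Separation holds. If $\varphi(x)$ is $\exists y\,\psi(x,y)$, then each $x$ in this set has a witness in $H_{\mathfrak s'}$. Since $H_{\mathfrak s'}\in\mathfrak M$, Collection holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\lambda>\aleph_1$ be a regular cardinal of $\mathfrak M$. Choose $(W,p)\in\mathcal G$ with $\lambda<p_0$. The models $\mathfrak M$ and $W$ have the same subsets of $\lambda$, so in $W$ too, $\lambda$ is a regular cardinal above $\aleph_1$. As $(W,p)$ is a stage, $TP(\lambda)$ holds in $W$, and therefore in $\mathfrak M$.
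\end{proof}

\begin{thebibliography}{99}

\bibitem{Ab} U. Abraham, Aronszajn trees on $\aleph_2$ and $\aleph_3$, \emph{Ann. Pure Appl. Logic} 24 (1983), 213--230.

\bibitem{Ad} W. Adkisson, Strong tree properties along many segments of successors of singulars, arXiv:2608.07689.

\bibitem{BLU} O. Ben-Neria, C. Lambie-Hanson and S. Unger, Diagonal supercompact Radin forcing, arXiv:1604.01564.

\bibitem{Cu} J. Cummings, Iterated forcing and elementary embeddings, in \emph{Handbook of Set Theory}, Springer, 2010, 775--883.

\bibitem{CF} J. Cummings and M. Foreman, The tree property, \emph{Adv. Math.} 133 (1998), 1--32.

\bibitem{C+} J. Cummings, Y. Hayut, M. Magidor, I. Neeman, D. Sinapova and S. Unger, The tree property on long intervals of regular cardinals, arXiv:2505.08118.

\bibitem{FW} M. Foreman and W. H. Woodin, The generalized continuum hypothesis can fail everywhere, \emph{Ann. of Math.} 133 (1991), 1--35.

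\bibitem{GS} M. Gitik and A. Sharon, On SCH and the approachability property, \emph{Proc. Amer. Math. Soc.} 136 (2008), 311--320.

\bibitem{GH} M. Golshani and Y. Hayut, The tree property on a countable segment of successors of singular cardinals, arXiv:1512.02792.

\bibitem{GM} M. Golshani and R. Mohammadpour, The tree property at double successors of singular cardinals of uncountable cofinality, arXiv:1612.08358.

\bibitem{JP} H. Jakob and A. Poveda, On Shelah's approachability ideal, arXiv:2508.04374.

\bibitem{La} R. Laver, Making the supercompactness of $\kappa$ indestructible under $\kappa$-directed closed forcing, \emph{Israel J. Math.} 29 (1978), 385--388.

\bibitem{MS} M. Magidor and S. Shelah, The tree property at successors of singular cardinals, \emph{Arch. Math. Logic} 35 (1996), 385--404.

\bibitem{Mi} W. Mitchell, Aronszajn trees and the independence of the transfer property, \emph{Ann. Math. Logic} 5 (1972), 21--46.

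\bibitem{N1} I. Neeman, Aronszajn trees and failure of the singular cardinal hypothesis, \emph{J. Math. Log.} 9 (2009), 139--157.

\bibitem{N2} I. Neeman, The tree property up to $\aleph_{\omega+1}$, \emph{J. Symb. Log.} 79 (2014), 429--459.

\bibitem{Ro} A. Robinson, Infinite forcing in model theory, in \emph{Proceedings of the Second Scandinavian Logic Symposium}, North-Holland, 1971, 317--340.

\bibitem{Si} D. Sinapova, The tree property and the failure of SCH at uncountable cofinality, \emph{Arch. Math. Logic} 51 (2012), 553--562.

\bibitem{SU} D. Sinapova and S. Unger, The tree property at $\aleph_{\omega^2+1}$ and $\aleph_{\omega^2+2}$, \emph{J. Symb. Log.} 83 (2018), 669--682.

\bibitem{Sp} E. Specker, Sur un probl\`eme de Sikorski, \emph{Colloq. Math.} 2 (1949), 9--12.

\bibitem{TT} S. Todorcevic and V. Torres P\'erez, Conjectures of Rado and Chang and special Aronszajn trees, \emph{Math. Log. Q.} 58 (2012), 342--347.

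\bibitem{Ts} K. Tsaprounis, Elementary chains and $C^{(n)}$-cardinals, \emph{Arch. Math. Logic} 53 (2014), 89--118.

\bibitem{U1} S. Unger, Aronszajn trees and the successors of a singular cardinal, \emph{Arch. Math. Logic} 52 (2013), 483--496.

\bibitem{U2} S. Unger, The tree property below $\aleph_{\omega\cdot2}$, \emph{Ann. Pure Appl. Logic} 167 (2016), 247--261.

\end{thebibliography}

\end{document}
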